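\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\phi}{\varphi}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\Ktop}{K^{\mathrm{top}}_*}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Crossed products by mapping class groups]{Weighted crossed products and the Baum--Connes isomorphism for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

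\begin{abstract}
We prove that the assembly map
\[
\Ktop(G;D)\longrightarrow K_*(D\rtimes_r G)
\]
is an isomorphism whenever $G$ is a subgroup of the mapping class group of an oriented surface of finite type and $D$ is a separable $G$-$\ca$-algebra. Thus mapping class groups satisfy the Baum--Connes conjecture with arbitrary coefficients. The proof carries $K$-theory classes from the reduced crossed product to the full one through a scale of weighted Banach algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a discrete group acting on a non-degenerate $\ca$-correspondence $X$. The isomorphism
\[
\O_X\rtimes_r G\simeq \O_{X\rtimes_r G}
\]
was found by Hao and Ng \cite{HN} for amenable groups and by Katsoulis \cite{Ka} for all discrete groups. Dor-On and Thompson \cite{DT1} have since extended it to locally compact groups, while its analogue for the full crossed product has turned out to be false \cite{DT2,MS}. These results say where a crossed product may be formed, but they do not compute it. For non-amenable $G$, even its $K$-theory is usually unknown. The expected answer is the \textit{Baum--Connes conjecture with coefficients} \cite{BCH}, according to which the assembly map
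\begin{equation}\label{BC}
\Ktop(G;D)\longrightarrow K_*(D\rtimes_r G)
\end{equation}
is bijective for every separable $G$-$\ca$-algebra $D$. This holds for a-T-menable groups \cite{HK} and for hyperbolic groups \cite{La2}, and it fails for certain non-exact groups \cite{HLS}.

Our main result, Theorem~\ref{main}, establishes the conjecture with coefficients for mapping class groups and all their subgroups. Injectivity of (\ref{BC}) was known for these groups, since they are exact \cite{Ha,Ki,Hi}. They were also known to have the rapid decay property \cite{BM} and to satisfy the Farrell--Jones conjecture \cite{BB}. To our knowledge, surjectivity with arbitrary coefficients had been obtained only in special cases, such as the braid groups \cite{Sc}.

As in \cite{Ka}, we study a $\ca$-crossed product through smaller algebras which are not $\ca$-algebras. In Section 2 we show that, for an exact group, it is enough to prove that
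\begin{equation}\label{lift}
K_*(D\rtimes G)\longrightarrow K_*(D\rtimes_r G)
\end{equation}
is surjective for every $D$. Each class on the right of (\ref{lift}) lifts to a Banach algebra defined by a small exponential weight. In Section 3 we enlarge the weight until the class reaches $\ell^1(G,D)$. The use of small exponential weights comes from Lafforgue \cite{La1,La2}, who also proposed in \cite{La3} to compare different weights by an Oka principle in the sense of Bost \cite{Bo}. Proposition~\ref{bump} is a statement of that kind.

Enlarging the weight requires length functions that satisfy an exact four point identity and whose level sets are Schur multipliers of polynomial norm. We construct them in Sections 4 and 5. The construction uses the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF}. The passage from coarse to exact statements is inspired by \cite{BBFS}, the use of thick pieces of curve graphs together with separability by \cite{BBF2}, and the splitting of a kernel according to medians by \cite{Mi}. The key geometric step is Lemma~\ref{states}: curves lying on opposite sides of a marking see only a bounded amount of information about each other. In the last section we return to Cuntz--Pimsner algebras.

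\section{Crossed products and their $K$-theory}

All groups are countable and discrete, and all coefficient algebras are separable. We write $\rtimes$ and $\rtimes_r$ for the full and reduced crossed products, and $u_g$ for the implementing unitaries. By passing to the unitization of $D$ and to $D\otimes C(\mathbb{T})$, each assertion below about all coefficient algebras may be checked for unital $D$ and in one degree.

Let $G$ be exact, so that it acts amenably on a compact metrizable space $\Omega$; see \cite[Chapters 4 and 5]{BO}. Let $\T$ be the universal unital $\ca$-algebra generated by the range of a unital completely positive map $\iota\colon C(\Omega)\to\T$. It carries an action of $G$, and its abelianization is $C(\operatorname{Prob}\Omega)$. For a unital $G$-$\ca$-algebra $D$, set
\[
\A=D\rtimes_r G,\qquad \B=(D\otimes C(\Omega))\rtimes G,\qquad \P=(D\otimes_{\max}\T)\rtimes G.
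\]
By amenability $\B$ is also the reduced crossed product, and so $\A\subseteq\B$. The equivariant map $\operatorname{id}\otimes\iota$ induces a unital completely positive map $\Psi\colon\B\to\P$. It is multiplicative on $\A$ and its range generates $\P$.

Suppose that $\pi$ is a representation of $\B$ and that the subspace $\mathcal{K}$ reduces $\pi(\A)$. The compression of $\pi|_{C(\Omega)}$ to $\mathcal K$ is equivariant and commutes with $D$. Hence there is a representation $\rho$ of $\P$ with
\begin{equation}\label{compress}
\rho(\Psi(b))=P_{\mathcal K}\pi(b)|_{\mathcal K},\qquad b\in\B.
\end{equation}
In particular, $\Psi$ has a left inverse which is a $*$-homomorphism.

\begin{lemma}\label{separate}
If $b\in M_n(\B)$ is selfadjoint and $\Psi(b)$ is invertible, then there exists $a\in M_n(\A)$ such that $\re(ba)$ is positive and invertible.
\end{lemma}

\begin{proof}
Otherwise the Hahn--Banach theorem gives a state of $M_n(\B)$ which vanishes on $\re(ba)$, and therefore on $ba$, for all $a\in M_n(\A)$. Write its GNS representation as $\pi^{(n)}$, with cyclic vector $\xi$. The closure of $\pi^{(n)}(M_n(\A))\xi$ has the form $\mathcal K^n$, where $\mathcal K$ reduces $\pi(\A)$. It contains $\xi$ and is orthogonal to $\pi^{(n)}(b)\xi$. By (\ref{compress}) we get $\rho^{(n)}(\Psi(b))\xi=0$, a contradiction.
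\end{proof}

We now argue as in Lyapunov's inertia theorem. For $a$ and $b$ as above and $\lambda\in\mathbb R$, the element $b(a-i\lambda)$ has the same real part as $ba$, so it is invertible. Since $b$ is invertible, the spectrum of $a$ misses the imaginary axis. Let $\ind(b)\in K_0(\A)$ be the class of the Riesz idempotent of $a$ for the right half plane. The admissible $a$ form a convex set, so $\ind(b)$ is well defined. It is locally constant in $b$. If $b\in M_n(\A)$ we may take $a=b$, and $\ind(b)$ is then the class of the positive spectral projection of $b$.

\begin{proposition}\label{inject}
The map $K_*(\A)\to K_*(\P)$ induced by $\Psi$ is injective.
\end{proposition}

\begin{proof}
We use the linearization trick. Identify $\A$ with $\Psi(\A)$, and let $p,q\in M_n(\A)$ be projections which are homotopic in $M_n(\P)$. Join $2p-1$ to $2q-1$ by a piecewise linear path $h_t$ of selfadjoint invertibles whose vertices are matrices over the algebra generated by $\Psi(\B)$. Any product of elements of $\Psi(\B)$ is an entry of $(1-N)^{-1}$ for some strictly upper triangular matrix $N$ over $\Psi(\B)$. Taking direct sums, we can write
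\[
h_t=k_t+v^*L^{-1}w_t+w_t^*(L^*)^{-1}v,\qquad L=1-N.
\]
Here $k_t\in M_n(\A)$ is selfadjoint, $v$ and $w_t$ are scalar matrices, $k_t$ and $w_t$ are continuous in $t$, and $w_0=w_1=0$. The matrix
\[
\begin{pmatrix} k_t&v^*&w_t^*\\ v&0&-L^*\\ w_t&-L&0\end{pmatrix}
\]
has entries in $\Psi(\B)$, and it is invertible because its Schur complement is $h_t$. At $t=0,1$ we can scale $v$ and $N$ down to $0$ without losing invertibility. Thus, for a scalar symmetry $J$, the matrices $(2p-1)\oplus J$ and $(2q-1)\oplus J$ are joined by a path on which $\ind$ is defined. It follows that $[p]=[q]$ in $K_0(\A)$.
\end{proof}

\begin{theorem}\label{criterion}
Let $G$ be exact and assume that \textup{(\ref{lift})} is surjective for every $D$. Then $G$ satisfies the Baum--Connes conjecture with coefficients.
\end{theorem}

\begin{proof}
We first claim that
\begin{equation}\label{onestep}
K_*(D\rtimes_r G)\longrightarrow K_*\big((D\otimes_{\max}\T)\rtimes_r G\big)
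\end{equation}
is injective for every unital $D$. Let $E$ be the mapping cone of $D\to D\otimes_{\max}\T$. A class $\kappa$ in the kernel of (\ref{onestep}) comes from $K_*(E\rtimes_r G)$ and hence, by assumption, from $K_*(E\rtimes G)$. Therefore $\kappa$ has a lift to $K_*(D\rtimes G)$ which vanishes in $K_*(\P)$. The map $D\rtimes G\to\P$ factors through $\Psi|_{\A}$, so $\kappa=0$ by Proposition~\ref{inject}.

Let $D_N$ be the maximal tensor product of $D$ with $N$ copies of $\T$, and let $\iota_1,\dots,\iota_N$ be the corresponding copies of $\iota$. By the claim, $K_*(\A)\to K_*(D_N\rtimes_r G)$ is injective. The averages $\frac1N\sum_j\iota_j$ are unital, completely positive and equivariant. Their ranges commute with $D$, and the images of any two fixed functions commute up to $O(1/N)$. Put $Y=\operatorname{Prob}\Omega$. We obtain a $*$-homomorphism
\[
(D\otimes C(Y))\rtimes G\longrightarrow \prod_N (D_N\rtimes_r G)\Big/\bigoplus_N (D_N\rtimes_r G).
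\]
The action on $Y$ is amenable \cite{Hi}, so the domain contains $\A$, and on $\A$ the map is the diagonal embedding. A class in $K_0(\A)$ which vanishes in the domain therefore vanishes in $K_0(D_N\rtimes_r G)$ for large $N$, and so it is zero.

Thus $D\to D\otimes C(Y)$ induces an injection on the right side of (\ref{BC}). By \cite[Section 3]{Hi} it induces an isomorphism on the left side, and by Tu's theorem \cite{Tu} the assembly map for $D\otimes C(Y)$ is bijective. Hence so is the assembly map for $D$.
\end{proof}

\section{Weighted crossed products}

Let $G$ be finitely generated, with identity $e$ and word length $|\cdot|$. The \textit{Schur norm} of a kernel $s\colon G\times G\to\mathbb C$ is the infimum of $\sup\|\xi(x)\|\sup\|\eta(y)\|$ over all Hilbert space factorizations $s(x,y)=\langle\eta(y),\xi(x)\rangle$.

\begin{definition}\label{shielded}
Let $\Lambda$ be a finite $G$-set. For $i\in\Lambda$ let $\phi_i,\psi_i\colon G\times G\to\mathbb Z_{\ge0}$ satisfy $\phi_{gi}(gx,gy)=\phi_i(x,y)$ and $\psi_{gi}(gx,gy)=\psi_i(x,y)$. Let $\ell(x,y)\in\mathbb R^{\Lambda\sqcup\Lambda}$ be the vector of all their values, with the Euclidean norm. These data form a \textit{shielded system} if the following hold for some $C\ge1$.
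\begin{itemize}
\item[(L1)] Each $\phi_i$ and each $\psi_i$ satisfies the triangle inequality.
\item[(L2)] If $\psi_i(x_0,x_3)\ge\psi_i(x_0,x_1)+\psi_i(x_2,x_3)+C$, then
\[
\phi_i(x_0,x_3)+\phi_i(x_1,x_2)=\phi_i(x_0,x_2)+\phi_i(x_1,x_3).
\]
\item[(L3)] $\|\ell(x,y)\|\le C\max_i\min\{\phi_i(x,y),\psi_i(x,y)\}+C$.
\item[(L4)] For each $s>0$ there is $t>0$ with $\sum_g \exp(-\omega_{s,t}(g))<\infty$, where
\[
\omega_{s,t}(g)=\max\{s|g|,\ t\|\ell(e,g)\|\}.
\]
\item[(L5)] For $n\ge2$, the indicator of any level set of any $\phi_i$ or $\psi_i$ agrees on $\{|x^{-1}y|\le n\}$ with a kernel of Schur norm at most $n^C$.
\end{itemize}
\end{definition}

Fix such a system and a unital $D$, and let $\A=D\rtimes_rG$. Unadorned norms of elements of $C_c(G,D)$ are taken in $\A$. For $f=\sum_g f_gu_g$ we write $\hat f(g)=f_gu_g$.

A \textit{weight} is a subadditive function $\omega\colon G\to[0,\infty)$ with finite sublevel sets. We let $\A_\omega$ be the completion of $C_c(G,D)$ in the norm
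\[
\|f\|_\omega=\inf\Big\{\sum_j \exp(m_j)\|f_j\| \ :\ f=\sum_jf_j,\ \ \supp f_j\subseteq\{\omega\le m_j\}\Big\},
\]
where the sums are finite. This is a unital Banach algebra which maps contractively to $\A$.

For a left invariant function $F\colon G^{k+1}\to\mathbb C$ and $f_1,\dots,f_k\in C_c(G,D)$, put
\[
F[f_1,\dots,f_k]=\sum_{g_1,\dots,g_k}F(e,g_1,g_1g_2,\dots,g_1\cdots g_k)\,\hat f_1(g_1)\cdots\hat f_k(g_k).
\]

\begin{lemma}\label{multi}
Assume that $F=\sum_p c_p\prod_q s_{pq}$ on all tuples $(x_0,\dots,x_k)$ with $x_{j-1}^{-1}x_j\in\supp f_j$. Here $c_p\in\mathbb C$, and each $s_{pq}$ is a kernel in two of the variables, of Schur norm $\|s_{pq}\|$. Then
\[
\|F[f_1,\dots,f_k]\|\le\Big(\sum_p|c_p|\prod_q\|s_{pq}\|\Big)\prod_j\|f_j\|.
\]
\end{lemma}

\begin{proof}
Represent $\A$ faithfully on $\mathcal H$. By Fell absorption, the matrix $(\hat f(x^{-1}y))_{x,y}$ has norm $\|f\|$ on $\ell^2(G,\mathcal H)$. Form the product of these matrices for $f_1,\dots,f_k$. For each factor $\langle\eta(x_b),\xi(x_a)\rangle$ with $a<b$, modify the product as follows. At position $b$, insert the diagonal operator that tensors with $\eta(x_b)$ in a new tensor leg. At position $a$, insert the adjoint of the corresponding operator for $\xi$. Amplify the operators in between. Summing the results over $p$, with coefficients $c_p$, gives the matrix of $F[f_1,\dots,f_k]$.
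\end{proof}

By (L1), the entries of $\ell(x,y)$ are $O(n)$ when $|x^{-1}y|=O(n)$. Suppose that $|F|\le1$ and that $F$ depends only on the vectors $\ell(x_a,x_b)$ for $O(k)$ pairs of points at distance $O(n)$. Expanding over all possible values and using (L5), we see that the constant in Lemma~\ref{multi} is then $n^{O(k)}$.

For a unit vector $u\in[0,\infty)^{\Lambda\sqcup\Lambda}$ put $\nu_u(g)=\max_{h\in G}\langle hu,\ell(e,g)\rangle$. This function is subadditive.

\begin{lemma}\label{straight}
For each such $u$ there is $\eta_u>0$ with the following property. For each $t>0$ and all large $n$, there is a left invariant function $\chi\colon G^3\to\{1,2,\dots\}$, with $\chi(x,y,z)$ depending only on $\ell(x,y)$, $\ell(x,z)$ and $\ell(y,z)$, such that the following holds. Suppose that $x_0,\dots,x_6\in G$ and $M_1,\dots,M_6\in[n,3n]$ satisfy
\begin{equation}\label{window}
t\|\ell(x_{j-1},x_j)\|\le M_j\ \ (1\le j\le 6),\qquad (1+\eta_u)\,t\,\nu_u(x_0^{-1}x_6)>\sum_jM_j.
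\end{equation}
Then, for all $a<b<c<d$,
\begin{align*}
\chi(x_a,x_b,x_c)&=\chi(x_a,x_b,x_d),\\
\chi(x_a,x_c,x_d)&=\chi(x_a,x_b,x_d)+\chi(x_b,x_c,x_d).
\end{align*}
\end{lemma}

\begin{proof}
Let $u_0$ be the least non-zero coordinate of $u$. Set
\[
\beta=\min\Big\{\frac{u_0}{4|\Lambda|},\frac1{2C+2}\Big\},\qquad \eta_u=\frac{\beta^2}{648}.
\]
Let $I(x,y)=\{i: t\psi_i(x,y)>\beta n\}$ and define
\[
\chi(x,y,z)=\max\Big\{1,\sum_{i\in I(x,y)}\big(\phi_i(x,z)-\phi_i(y,z)\big)\Big\}.
\]

Assume (\ref{window}), and choose a translate $u'$ of $u$ with $\nu_u(x_0^{-1}x_6)=\langle u',\ell(x_0,x_6)\rangle$. For $a<b$ put $M_{ab}=M_{a+1}+\dots+M_b$. By (L1),
\[
t\|\ell(x_a,x_b)\|\le M_{ab},\qquad t\langle u',\ell(x_a,x_b)\rangle\ge M_{ab}-18\eta_un.
\]
Hence
\begin{equation}\label{linear}
\|t\ell(x_a,x_b)-M_{ab}u'\|\le(36\eta_unM_{ab})^{1/2}\le\beta n.
\end{equation}
It follows that $I(x_a,x_b)$ is the set $I$ of those $i$ for which the $\psi_i$-coordinate of $u'$ is non-zero. By (L3) and (\ref{linear}), for large $n$ there is an $i\in I$ whose $\phi_i$-coordinate is non-zero as well. The sum defining $\chi(x_a,x_b,x_c)$ is therefore at least $(u_0-2|\Lambda|\beta)n/t\ge1$. The second identity now follows by telescoping. Finally, for $i\in I$,
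\[
\psi_i(x_a,x_d)-\psi_i(x_a,x_b)-\psi_i(x_c,x_d)\ge(u_0-3\beta)n/t\ge C,
\]
and the first identity follows from (L2).
\end{proof}

\begin{proposition}\label{bump}
Let $s,t>0$, let $\omega\ge\omega_{s,t}$ be a weight, and let $\omega'=\max\{\omega,(1+\eta_u)t\nu_u\}$. Then $K_1(\A_{\omega})$ and $K_1(\A_{\omega'})$ have the same image in $K_1(\A)$.
\end{proposition}

\begin{proof}
After replacing $D$ by a matrix algebra, we may represent a class in $K_1(\A_\omega)$ by some $z\in C_c(G,D)$ which is invertible in $\A_\omega$. Choose $f\in C_c(G,D)$ with $\|1-zf\|_\omega<1$. The same inequality holds for the weight $(1+\epsilon)\omega$ if $\epsilon>0$ is small. The Neumann series then gives an expansion $z^{-1}=\sum_{m\ge0}z_m$ in $\A$, where $z_m$ is supported in $\{\omega\le m\}$ and $\|z_m\|=O(\exp(-(1+\epsilon)m))$.

Let $n$ be large. The implied constants below do not depend on $n$, or on the parameters $k$, $\tau$ and $\lambda$. Put $z'=\sum_{m\le n}z_m$, $r_0=1-z'z$ and $r_1=1-zz'$. Then $r_0$ and $r_1$ are supported in $\{\omega\le n+O(1)\}$ and have norm $O(\exp(-(1+\epsilon)n))$. The matrices
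\[
U=\begin{pmatrix}(1+r_1)z&-r_1\\ r_0&z'\end{pmatrix},\qquad
U^{-1}=\begin{pmatrix}z'&r_0\\ -r_1&(1+r_1)z\end{pmatrix}
\]
are inverse to each other. With $p_0=\operatorname{diag}(1,0)$ we have
\[
Up_0U^{-1}=p_0+a,\qquad a=\begin{pmatrix}-r_1^2&(1+r_1)zr_0\\ r_0z'&r_0^2\end{pmatrix}.
\]
The element $a\in C_c(G,M_2(D))$ is a sum of $O(n)$ \textit{pieces}. Each piece is supported in $\{\omega\le M\}$ for some $M\in[n,3n]$ and has norm $O(\exp(-(1+\epsilon)M))$. We will deform $a$ to $0$.

\smallskip
\textit{The deformation.} Let $\Sigma=\{\omega\le 6n\}$ and let $\chi$ be as in Lemma~\ref{straight}. For $f$ supported in $\Sigma$ and $\tau\in[0,1]$, define a $\Sigma\times\Sigma$ matrix by
\[
\Phi_\tau(f)_{g,h}=\tau^{\chi(e,g,gh)}\hat f(g).
\]
Then $\Phi_0(f)=0$, while $\Phi_1(f)$ is the column $(\hat f(g))_g$ times the row $\mathbf 1=(1,\dots,1)$. For $\tau\in[1,2]$, move this column linearly to $f\delta_e$. Thus $\Phi_2(f)=f\otimes Q$, where $Q=\delta_e\mathbf 1$ is a scalar idempotent of rank one. We write $p_0$ also for $p_0\otimes1$. Since $p_0+a$ is idempotent, $E_\tau=p_0+\Phi_\tau(a)$ satisfies
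\[
\Delta_\tau:=E_\tau^2-E_\tau=\Phi_\tau(a)^2-\Phi_\tau(a^2).
\]

We claim that the spectral radius of $\Delta_\tau$, as a matrix over $\A_{\omega'}$, is less than $1/4$. For $\tau\in[1,2]$, $\Delta_\tau$ is a column with sum zero times $\mathbf 1$, so $\Delta_\tau^2=0$.

Let $\tau\in[0,1]$ and let $k$ be a multiple of $3$. The $(g,h)$ entry of $\Delta_\tau^k$ is $F[a,\dots,a]$, with $2k$ arguments, where $F(x_0,\dots,x_{2k})$ is a sum of $2^k$ terms. To obtain a term, delete some of the points of odd index, call the remaining points $y_0,\dots,y_r$, put $y_{r+1}=y_rh$, and take
\[
(-1)^{2k-r}\,1_{\{y_0^{-1}y_1=g\}}\prod_{j=1}^r\tau^{\chi(y_{j-1},y_j,y_{j+1})}.
\]
Replace the arguments by pieces $a_1,\dots,a_{2k}$, with parameters $M_1,\dots,M_{2k}$. The indicator above has Schur norm one, so Lemma~\ref{multi} gives
\[
\|F[a_1,\dots,a_{2k}]\|\le n^{O(k)}\exp\Big(-(1+\epsilon)\sum_jM_j\Big).
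\]
Suppose that one of the windows $x_{6j},\dots,x_{6j+6}$ satisfies (\ref{window}). By Lemma~\ref{straight}, deleting or restoring $x_{6j+3}$ changes the sign of a term and nothing else. Hence $F$ vanishes on such a tuple. The first condition in (\ref{window}) always holds here, because $\omega\ge\omega_{s,t}$. So on every tuple that contributes, the second condition fails in every window. By subadditivity, $F[a_1,\dots,a_{2k}]$ is supported in $\{\omega'\le\sum_jM_j\}$. Summing over the choices of pieces, we get
\[
\|(\Delta_\tau^k)_{g,h}\|_{\omega'}\le n^{O(k)}\exp(-2k\epsilon n).
\]
This proves the claim for large $n$.

Consequently the spectrum of $E_\tau$ over $\A_{\omega'}$ misses the line $\re\zeta=1/2$. Over $\A$, the same is true of $p_0+\lambda\Phi_\tau(a)$ for all $\lambda\in[0,1]$. Indeed, for $\zeta$ on this line,
\[
(p_0-\zeta)^{-1}\lambda\Phi_\tau(a)=\Phi_\tau\big(\lambda(p_0-\zeta)^{-1}a\big),
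\]
and this matrix has spectral radius at most $n^{O(1)}\|a\|<1$. For $\tau\le1$ this follows from Lemma~\ref{multi}, and for $\tau\ge1$ it follows from the column-times-row form.

\smallskip
\textit{The lift.} Let $q(\tau,\lambda)$ be the Riesz idempotent of $p_0+\lambda\Phi_\tau(a)$ for the half plane $\re\zeta>1/2$. Choose a continuous path of invertibles $V_\tau$ over $\A_{\omega'}$ with $V_0=1$ and $V_\tau p_0V_\tau^{-1}=q(\tau,1)$. The matrix $\tilde U=U\otimes Q+1\otimes(1-Q)$ also conjugates $p_0$ to $q(2,1)$. Hence
\[
\tilde z=p_0V_2^{-1}\tilde Up_0
\]
is an invertible matrix over $\A_{\omega'}$.

It remains to show that $[\tilde z]=[z]$ in $K_1(\A)$. We have $q=p_0$ on the sides $\tau=0$ and $\lambda=0$ of the parameter rectangle. So there is a continuous family of invertibles $V(\tau,\lambda)$ over $\A$ which conjugates $p_0$ to $q(\tau,\lambda)$ and equals $1$ on these sides. The path $V(\tau,1)^{-1}V_\tau$ starts at $1$ and commutes with $p_0$. We may therefore replace $V_2$ by $V(2,1)$ in computing $[\tilde z]$.

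Along the side $\tau=2$, the idempotents are amplified from the Riesz idempotents $q_\lambda$ of $p_0+\lambda a$. These are implemented by $q_\lambda p_0+(1-q_\lambda)(1-p_0)=1+O(\|a\|)$. The same reasoning shows that $[\tilde z]$ is the class of $p_0(1+O(\|a\|))Up_0$. This element tends to $z$ as $n\to\infty$, so $[\tilde z]=[z]$ for large $n$.
\end{proof}

\begin{theorem}\label{abstractBC}
If $G$ admits a shielded system, then \textup{(\ref{lift})} is surjective for every $D$. If $G$ is also exact, then it satisfies the Baum--Connes conjecture with coefficients.
\end{theorem}

\begin{proof}
By compactness there are non-negative unit vectors $u_1,\dots,u_p$ and $\lambda>1$ such that $\max_j(1+\eta_{u_j})\langle u_j,v\rangle\ge\lambda\|v\|$ for all $v\ge0$. Applying Proposition~\ref{bump} $p$ times, we see that a class in $K_1(\A)$ which lifts to $\A_{\omega_{s,t}}$ also lifts to $\A_{\omega_{s,\lambda t}}$.

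Every class in $K_1(\A)$ is represented by a finitely supported invertible matrix. Such a matrix is invertible over $\A_{\omega_{s,t}}$ for small $s,t>0$, as one sees from a finitely supported approximate inverse. The class therefore lifts to $\A_{\omega_{s,t}}$ for this $s$ and every $t$.

For $t$ as in (L4), the set $\{\omega_{s,t}\le m\}$ has $O(\exp m)$ elements. So the norm of $\A_{\omega_{s,t}}$ dominates a multiple of the $\ell^1$ norm, and the class lifts to $D\rtimes G$. The last assertion follows from Theorem~\ref{criterion}.
\end{proof}

\section{Length functions from projections}

Let $\M$ be a connected graph and let $\W$ be a set. An \textit{object} is a vertex of $\M$ or an element of $\W$. Assume that each $W\in\W$ carries a symmetric function $d_W$ with values in $\mathbb Z_{\ge0}$, defined on pairs of objects other than $W$ and satisfying the triangle inequality. Following \cite{BBF}, assume also that for some integer $\theta\ge1$:
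\begin{itemize}
\item[(P1)] $d_W(a,b)\le\theta$ if $a=b$ or if $a,b$ are adjacent vertices;
\item[(P2)] $\min\{d_V(a,W),d_W(a,V)\}\le\theta$ for distinct $V,W\in\W$ and $a\ne V,W$.
\end{itemize}
For vertices $x,y$ let $\W(x,y)=\{W:d_W(x,y)>5\theta\}$. For distinct $U,V\in\W(x,y)$ write $U<V$ if $d_V(x,U)\le\theta$.

\begin{lemma}\label{order}
The relation $<$ is a linear order, and $U<V$ implies $d_U(V,y)\le\theta$. Moreover $|\W(x,y)|\le d_{\M}(x,y)$.
\end{lemma}

\begin{proof}
By (P2), any two elements are comparable. If $U<V$, then $d_V(U,y)>4\theta$. So $d_U(V,y)\le\theta$ and $d_U(x,V)>4\theta$, which excludes $V<U$. If $U<V<W$, then $d_V(U,W)>3\theta$. So $d_W(U,V)\le\theta$ and $d_W(x,U)\le2\theta$, which excludes $W<U$.

Fix a geodesic from $x$ to $y$, and assign to $W\in\W(x,y)$ the first vertex $z$ on it with $d_W(x,z)>2\theta$. Then $d_W(z,y)>2\theta$. If $U<V$ were assigned the same $z$, we would have $d_V(z,U)>\theta$, hence $d_U(z,V)\le\theta$ and $d_U(z,y)\le2\theta$. So the assignment is injective.
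\end{proof}

Consider a sequence of objects $V_0,\dots,V_{k+1}$ with $V_1,\dots,V_k\in\W$, in which each of $V_1,\dots,V_k$ differs from its neighbours. Its \textit{angles} are the numbers $d_{V_j}(V_{j-1},V_{j+1})$, $1\le j\le k$. We call it a \textit{chain} if all its angles exceed $7\theta$. Induction on $j-i$, using (P2), shows that in a chain
\begin{equation}\label{local}
V_i\ne V_j\quad\text{and}\quad d_{V_j}(V_i,V_{j-1})\le\theta\qquad\text{whenever } i<j,\ V_j\in\W.
\end{equation}
The same holds in the reverse direction. Hence the interior terms of a chain from $x$ to $y$ form an increasing sequence in $\W(x,y)$. Conversely, in any increasing sequence in $\W(x,y)$, completed by $x$ and $y$, the angle at $V$ is within $2\theta$ of $d_V(x,y)$.

For $K\in\{20\theta,50\theta\}$, the \textit{$K$-score} of a sequence is
\[
\sum_{j=1}^k\big(\min\{d_{V_j}(V_{j-1},V_{j+1}),2K\}-K\big).
\]
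Let $\sigma_K(x,y)\ge0$ be the largest $K$-score of an increasing sequence in $\W(x,y)$, completed by $x$ and $y$. A sequence attaining it is called \textit{optimal}. We set
\[
\phi=\sigma_{20\theta},\qquad\psi=\sigma_{50\theta}.
\]

Inserting or deleting a term changes each of the two neighbouring angles by at most $2\theta$. An optimal sequence therefore has all its angles at least $K-4\theta$, and it contains every $W$ with $d_W(x,y)>K+6\theta$. In particular, \textit{$\sigma_K(x,y)$ is the largest $K$-score of a chain from $x$ to $y$}. We also have
\begin{equation}\label{count}
|\{W:d_W(x,y)\ge102\theta\}|\le\sigma_K(x,y)\le K|\W(x,y)|.
\end{equation}

\begin{lemma}\label{cut}
Let $x,V_1,\dots,V_k,y$ be optimal and let $z$ be a vertex. Then there is an index $c\in\{0,\dots,k\}$ with the following properties.
\begin{itemize}
\item[(i)] $(x,V_1,\dots,V_j,z)$ is a chain for $j\le c$, and $(z,V_{j+1},\dots,V_k,y)$ is a chain for $j\ge c$.
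\item[(ii)] $d_{V_j}(z,V_{j+1})\le\theta$ for $1\le j<c$, and $d_{V_j}(z,V_{j-1})\le\theta$ for $c+1<j\le k$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $i$ be the first index less than $k$ with $d_{V_i}(z,V_{i+1})>\theta$, and put $i=k$ if there is none. By (P2) and induction, $d_{V_j}(z,V_{j-1})\le\theta$ for all $j>i$. All angles are at least $16\theta$. So we may take $c=i$ if $d_{V_i}(V_{i-1},z)\ge8\theta$, and $c=i-1$ otherwise.
\end{proof}

\begin{proposition}\label{fourpoint}
The functions $\phi$ and $\psi$ satisfy the triangle inequality up to the additive constant $200\theta$. If $\psi(x_0,x_3)>\psi(x_0,x_1)+\psi(x_2,x_3)+300\theta$, then
\[
\phi(x_0,x_3)+\phi(x_1,x_2)=\phi(x_0,x_2)+\phi(x_1,x_3).
\]
\end{proposition}

\begin{proof}
Each summand of a score lies in $[-K,K]$. So the score of each chain in Lemma~\ref{cut}(i) is within $2K$ of the corresponding partial sum of the optimal score. This gives the first assertion.

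For the second, take a $\psi$-optimal sequence from $x_0$ to $x_3$, and let $c_1,c_2$ be the indices given by Lemma~\ref{cut} for $x_1,x_2$. If $c_2\le c_1+2$, then cutting the sequence at $\min\{c_1,c_2\}$ and at $c_2$ contradicts the hypothesis. So there is $j$ with $c_1+1<j<c_2$. Put $W=V_j$. With respect to $d_W$, the vertices $x_0,x_1$ are within $\theta$ of $V_{j-1}$, and $x_2,x_3$ are within $\theta$ of $V_{j+1}$. Hence $d_W(x,y)\ge44\theta$ for $x\in\{x_0,x_1\}$ and $y\in\{x_2,x_3\}$.

Every $\phi$-optimal sequence from $x$ to $y$ therefore contains $W$. By (\ref{local}), any chain from $x$ to $W$ and any chain from $W$ to $y$ concatenate to a chain whose angle at $W$ is at least $42\theta$. This angle contributes exactly $20\theta$ to the score. Thus $\phi(x,y)$ is the sum of a function of $x$ and a function of $y$, and the identity follows.
\end{proof}

\section{The Baum--Connes isomorphism for mapping class groups}

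Let $S$ be a closed oriented surface of genus $g$ with $p$ punctures, where $\xi=3g-3+p\ge2$, and let $G$ be its mapping class group. We use the language of Masur and Minsky \cite{MM1,MM2}.

A \textit{curve} is an isotopy class of essential non-peripheral simple closed curves. A \textit{domain} is a connected essential subsurface other than a pair of pants; annuli and $S$ itself are allowed. A domain $Z$ has a curve graph $\C(Z)$, a projection $\pi_Z$ and a projection distance $d_Z$. A curve \textit{cuts} $Z$ if its projection is non-empty. We write $[a,b]_Z$ for a geodesic from $\pi_Z(a)$ to $\pi_Z(b)$.

Let $\M$ be the marking graph, whose edges are twists and flips. We regard a marking as the finite set of its base curves and transversals. The group $G$ acts properly and cocompactly on $\M$. We fix a marking $\mu$ and write $x$ for $x\mu$ when $x\in G$. The distance between the bases of two markings in the pants graph is denoted by $d_P$. A constant is \textit{uniform} if it depends only on $S$. We need the following known facts.

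\begin{itemize}
\item[(F1)] \cite{MM1,MM2,Be,BKMM} The graphs $\C(Z)$ are uniformly hyperbolic. The distance $d_Z(a,b)$ is bounded in terms of the intersection number $i(a,b)$. If $Z\subsetneq Y$, then $\pi_Z\pi_Y$ is uniformly close to $\pi_Z$, and if $d_Z(a,b)$ exceeds a uniform constant, then $[a,b]_Y$ passes uniformly close to $\partial Z$ (\textit{bounded geodesic image}). If $Y$ and $Z$ overlap, then $\min\{d_Y(a,\partial Z),d_Z(a,\partial Y)\}$ is uniformly bounded (\textit{Behrstock's inequality}).

\item[(F2)] \cite{CR,Wa} For curves $a,b$, the number $i(a,b)$ is bounded in terms of the supremum of $d_Z(a,b)$ over the domains cut by both.

\item[(F3)] \cite[Sections 5, 6 and 8]{MM2} Let $x,y$ be markings. For every large threshold, only finitely many $d_Z(x,y)$ exceed it. The sum of these over the non-annular $Z$ is comparable to $d_P(x,y)$, up to multiplicative and additive constants. Resolving a hierarchy gives a path from $x$ to $y$ with $O(d_\M(x,y)+1)$ edges, of which $O(d_P(x,y)+1)$ are flips. Its projection to each $\C(Z)$ stays uniformly close to $[x,y]_Z$.

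\item[(F4)] \cite{Kl} Suppose that simple geodesics $\sigma_n$, which are curves or arcs between cusps, have a Hausdorff limit containing a compact minimal lamination $\lambda_0$ with supporting domain $Z$. If $\lambda_0$ is not closed, then $\pi_Z(\sigma_n)$ converges to a point of $\partial\C(Z)$ which depends only on $\lambda_0$. If $\lambda_0$ is closed and $\sigma_n\ne\lambda_0$, then by the collar lemma $\sigma_n$ eventually crosses $\lambda_0$, and $\pi_Z(\sigma_n)$ tends to infinity.

\item[(F5)] For non-annular $Y$, the mapping class group of the interior of $Y$ acts acylindrically on $\C(Y)$ \cite{Bow}; the Farey graph case is elementary. There is a finite index subgroup of $G$ such that distinct domains in any one of its orbits have intersecting boundaries \cite[Proposition 5.8]{BBF}. The group $\pi_1(S)$ is conjugacy separable \cite{St}.

\item[(F6)] \cite{Pe} There is a quasimedian quasi-isometry $f$ from $G$ to the vertex set of a finite dimensional CAT(0) cube complex, with its combinatorial metric. Let $\bar f$ be a quasi-inverse. Since the coarse median of $G$ is the centroid of \cite{BM}, the following holds: if $v$ lies on a geodesic from $f(x)$ to $f(y)$, then $\pi_Z(\bar f(v))$ is uniformly close to $[x,y]_Z$ for every $Z$.
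\end{itemize}

For geodesic laminations and their Hausdorff limits we refer to \cite{CB}. We fix a complete hyperbolic metric of finite area on $S$ and realize curves as geodesics.

\subsection*{The projections}
A \textit{bar} is an ordered pair $W=(\alpha,\beta)$ of intersecting curves. Let $Y_W$ be the domain which they fill. For a curve $b$ cutting $Y=Y_W$, the integer
\[
q_W(b)=d_Y(\alpha,b)-d_Y(\beta,b)
\]
measures the position of $b$ along $[\alpha,\beta]_Y$. We first replace $q_W$ by a function which depends only on local data.

A \textit{$k$-test curve} of $W$ is a primitive non-peripheral closed curve in $Y$, not necessarily simple, with at most $k$ self-intersections and at most $k$ intersections with $\alpha\cup\beta$. Two crossing lifts of $k$-test curves cut the circle at infinity into four open arcs. A \textit{$k$-test} consists of two such lifts and a choice of two opposite arcs. A curve $b$ \textit{passes} the test if some lift of $b$ has an endpoint in each of the two chosen arcs. These notions do not depend on the metric, so they are $G$-equivariant. A curve which does not cut $Y$ passes no test.

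\begin{lemma}\label{tests}
There is a uniform constant $\theta_0$ with the following property. For each bar $W$ and all large $k$, if $b$ cuts $Y_W$ and $b'$ passes the same $k$-tests as $b$, then $b'$ cuts $Y_W$ and $|q_W(b)-q_W(b')|\le\theta_0$.
\end{lemma}

\begin{proof}
Give the interior of $Y=Y_W$ a complete hyperbolic metric of finite area. Its circle at infinity is obtained from that of $S$ by collapsing the gaps of the limit set of $\pi_1(Y)$. The essential components of $b\cap Y$ become simple geodesics, closed or joining cusps, and the tests can be read off from their lifts.

Let $b_k,b_k'$ satisfy the hypothesis, with $k\to\infty$. It suffices to prove the conclusion along a subsequence. We may assume that lifts of components $\sigma_k$ of $b_k\cap Y$ converge to a geodesic $L$. Axes of hyperbolic elements are dense among all geodesics. So there are tests whose two arcs are arbitrarily small neighbourhoods of the endpoints of $L$. Each of them is eventually passed by $b_k$, and hence by $b'_k$. Thus $b_k'$ cuts $Y$, and lifts of components $\sigma_k'$ of $b_k'\cap Y$ also converge to $L$.

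A simple geodesic which goes far into a cusp goes straight out of it. So if $L$ joins two cusps, then $\sigma_k=\sigma_k'$ eventually. Otherwise the image of $L$ accumulates on a compact minimal lamination, with supporting domain $Z\subseteq Y$. If $Z=Y$, then both sequences converge to the same point of $\partial\C(Y)$, and the conclusion follows from hyperbolicity. If $Z\ne Y$, then by (F4) and (F1) the geodesics from $\alpha$ and from $\beta$ to $\sigma_k$ eventually pass uniformly close to $\partial Z$. The same holds for $\sigma_k'$. So both $q_W(b_k)$ and $q_W(b_k')$ are uniformly close to $q_W(\partial Z)$.
\end{proof}

Let $J$ be an integer, to be chosen in Lemma~\ref{many}. A \textit{feature} is either an annulus, identified with its core curve, or a bar $(\alpha,\beta)$ with $i(\alpha,\beta)\le J$. There are finitely many $G$-orbits of features. Fix $k$ so that Lemma~\ref{tests} holds for all these bars; from now on, tests are $k$-tests. For a curve $b$ cutting $Y_W$, let $p_W(b)$ be the least value of $q_W$ on the curves that pass the same tests as $b$. Then $|p_W-q_W|\le\theta_0$.

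For curves $a,b$ crossing a curve $\alpha$, let $t_\alpha(a,b)$ be one plus the largest intersection number of a lift of $a$ and a lift of $b$ in the annular cover of $\alpha$, both lifts crossing the core. This function satisfies the triangle inequality and is uniformly close to $d_\alpha(a,b)$.

We now divide the features into colours. Let $W=(\alpha,\beta)$ be a bar, and let $(\alpha',\beta')$ be a translate of $W$ with the same domain. If $|q_W(\alpha')-q_W(\beta')|$ exceeds a suitable uniform constant, then a geodesic $[\alpha,\beta]_Y$ and its translate fellow travel along long subsegments. By acylindricity, this happens for only finitely many translates.

Conjugacy separability distinguishes each of these translates, other than $W$, from $W$ in a characteristic finite quotient of $\pi_1(S)$. The mapping classes which fix all conjugacy classes of such a quotient form a subgroup of finite index. By (F5) we therefore obtain a normal subgroup $N\subseteq G$ of finite index with the following property. If $V\ne W$ are features in one $N$-orbit, then either their domains overlap, or they are bars with the same domain and $q_W$ takes uniformly close values on the two curves of $V$.

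Let $\Lambda$ be the finite $G$-set of $N$-orbits of features. We write $\W_i$ for the orbit $i\in\Lambda$. Each object $a$ has a finite set of curves $\Gamma(a)$. For a marking this is the set of its curves, for an annulus it is the core, and for a bar $V=(\alpha,\beta)$ it is $\{\alpha,\beta\}\cup\partial Y_V$. Let $W\in\W_i$, and let $a,a'$ be markings or elements of $\W_i\setminus\{W\}$.
\begin{itemize}
\item If $W$ is a bar, let $p_W(a)$ be the maximum of $p_W$ over the curves in $\Gamma(a)$ that cut $Y_W$, and put $d_W(a,a')=|p_W(a)-p_W(a')|$.
\item If $W$ is an annulus $\alpha$, let $d_W(a,a')$ be the maximum of $t_\alpha(b,b')$ over the curves $b\in\Gamma(a)$ and $b'\in\Gamma(a')$ that cross $\alpha$.
\end{itemize}

\begin{lemma}
Conditions \textup{(P1)} and \textup{(P2)} hold for $\M$ and each $\W_i$, with a uniform $\theta$. In particular, $\theta$ does not depend on $J$.
\end{lemma}

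\begin{proof}
Up to uniform error, $d_W$ may be computed from any of the curves of the two objects that cut the domain of $W$. Condition (P1) is then clear.

Suppose that the domains of $V$ and $W$ overlap. If $a$ is a bar with the same domain as $V$, then $d_W(a,V)$ is uniformly bounded, and similarly with $V$ and $W$ exchanged. In all other cases (P2) is Behrstock's inequality.

Suppose now that $V$ and $W=(\alpha,\beta)$ are bars with the same domain $Y$. The two curves of $V$ project near one point $w\in[\alpha,\beta]_Y$. If $d_W(a,V)$ is large, then the geodesics from $\pi_Y(a)$ to both curves of $V$ pass near $w$, so $p_V(a)$ is close to $q_V(w)$. Up to uniform error, $q_V(w)$ lies between $q_V(\alpha)$ and $q_V(\beta)$, and both of these are close to $p_V(W)$. Hence $d_V(a,W)$ is uniformly bounded.
\end{proof}

We fix such a $\theta$, large compared with the uniform constants in (F1), (F3) and Lemma~\ref{tests}. Section 4 then gives equivariant functions $\phi_i,\psi_i$ on pairs of markings, and hence on $G\times G$.

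\begin{lemma}\label{many}
If $J$ is large enough, then $\phi_i,\psi_i$ satisfy \textup{(L3)} and \textup{(L4)}.
\end{lemma}

\begin{proof}
Let $n(x,y)$ be the number of features with $d_W(x,y)\ge102\theta$. We first show that
\begin{equation}\label{pants}
d_P(x,y)=O(n(x,y)+1).
\end{equation}
Choose constants $R\gg\theta$ and $T\gg R$, and call a domain $Z$ \textit{large} if $d_Z(x,y)\ge T$.

Let $Y$ be large and non-annular. Mark points on $[x,y]_Y$ at spacing $R$, at distance at least $R$ from both ends, so as to obtain at least $d_Y(x,y)/2R$ intervals. For the $j$-th marked point, choose a marking $z_j$ on the path of (F3) which projects uniformly close to it, and choose a curve $\alpha_j\in\pi_Y(z_j)$. If $i(\alpha_{j-1},\alpha_j)\le J$, then $(\alpha_{j-1},\alpha_j)$ is a bar with domain $Y$ which is counted by $n(x,y)$. Different intervals give different bars.

Otherwise, if $J$ is large, (F2) gives a domain $Z$ with $d_Z(\alpha_{j-1},\alpha_j)\ge2T$. Necessarily $Z\subsetneq Y$. By (F1) and (F3), $Z$ is large and $\partial Z$ projects uniformly close to the $j$-th interval. For fixed $Y$, a given $Z$ thus arises from at most two intervals.

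Moreover, $Z$ arises from at most one $Y$ of each complexity. Indeed, two such domains $Y,Y'$ would overlap. Since $\partial Z$ is disjoint from both boundaries, $d_Y(x,\partial Y')$ and $d_{Y'}(x,\partial Y)$ would both be at least $R/2$, contrary to Behrstock's inequality.

It follows that the sum of $d_Y(x,y)$ over the large $Y$ of a given complexity is bounded by a constant times the sum of $n(x,y)$ and the number of large domains of smaller complexity. Large annuli are counted by $n(x,y)$. Induction on complexity and (F3) now give (\ref{pants}).

If two markings have the same base, only the annuli around the base curves can satisfy $d_W>5\theta$. So by (\ref{count}), $\ell$ is bounded on such pairs, and it is also bounded on adjacent pairs. Proposition~\ref{fourpoint} and (F3) then give $\|\ell(x,y)\|=O(d_P(x,y)+1)$. Together with (\ref{pants}) and (\ref{count}), this proves (L3).

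For (L4), each marking $g\mu$ is reached from $\mu$ by a path with $O(|g|+1)$ edges and $O(\|\ell(e,g)\|+1)$ flips. Twists about the base curves commute, so a run of $m$ twists followed by at most one flip has at most $c(m+1)^\xi$ outcomes, for some constant $c$. The sum in (L4) is therefore bounded by a constant multiple of
\[
\sum_{r\ge0}\Big(c\exp(-c't)\sum_{m\ge0}(m+1)^\xi\exp(-c'sm)\Big)^{r+1},
\]
where $c'>0$ does not depend on $s$ or $t$. This is finite for large $t$.
\end{proof}

We fix $J$ accordingly. Constants may now depend on $J$.

\subsection*{The Schur estimate}
It remains to prove (L5).

\begin{lemma}\label{hull}
Let $x,m$ be markings and let $W\in\W_i(x,m)$. If a curve of $\Gamma(W)$ cuts a domain $Z$, then its projection lies within a bounded distance of $[x,m]_Z$. The bound does not depend on $x$, $m$, $W$ or $Z$.
\end{lemma}

\begin{proof}
Let $Y$ be the domain of $W$, so that $d_Y(x,m)\ge\theta$. If $\partial Y$ cuts $Z$, then $\pi_Z(\partial Y)$ is close to $[x,m]_Z$, by Behrstock's inequality or by bounded geodesic image. This suffices, because the curves of $\Gamma(W)$ do not cross $\partial Y$.

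In the remaining case $W=(\alpha,\beta)$ is a bar and $Z\subseteq Y$. There are finitely many orbits of bars, so we can choose $[\alpha,\beta]_Y$ with bounded length and with bounded intersection numbers between its vertices. It fellow travels $[x,m]_Y$ for a distance at least $\theta$, which settles the case $Z=Y$.

Let $Z\subsetneq Y$. Let $v,v'$ be vertices of $[\alpha,\beta]_Y$ at the two ends of the common part, with $v$ nearer to $x$. The geodesics $[x,v]_Y$ and $[v',m]_Y$ are far apart, so one of them stays away from $\partial Z$. Hence $\pi_Z(v)$ is close to $\pi_Z(x)$, or $\pi_Z(v')$ is close to $\pi_Z(m)$. Finally, $v$ and $v'$ have bounded intersection with $\alpha$ and $\beta$.
\end{proof}

Call two curves $a,b$ \textit{$H$-opposite} if
\[
d_Z(a,\mu)+d_Z(\mu,b)-d_Z(a,b)\le H
\]
for every domain $Z$ cut by both. We give $p_W(b)$ and $t_\alpha(a,b)$ the value $-\infty$ when $b$ does not cut the domain in question.

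\begin{lemma}\label{states}
For each $H$ there is a partition of the set of curves into finitely many classes such that any $b,b'$ in the same class have the following properties.
\begin{itemize}
\item[(i)] Let $W=(\alpha,\beta)$ be a feature such that $\alpha$ and $\beta$ are $H$-opposite to both $b$ and $b'$. Then $p_W(b)=p_W(b')$.
\item[(ii)] Let $\alpha,a$ be crossing curves which are $H$-opposite to both $b$ and $b'$, and suppose that $d_\alpha(a,\mu)\ge\theta$. Then
\[
\min\{t_\alpha(a,b),100\theta\}=\min\{t_\alpha(a,b'),100\theta\}.
\]
\item[(iii)] If $b$ is $H$-opposite to itself, then $b=b'$.
\end{itemize}
\end{lemma}

\begin{proof}
By (F2), only finitely many curves are $H$-opposite to themselves, so (iii) can be arranged by refining the partition. The curves form a totally bounded set in the Hausdorff metric. It is therefore enough to prove (i) and (ii) when $b$ and $b'$ are sufficiently close.

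Suppose that this fails. Then there are $b_n\ne b_n'$ converging to the same geodesic lamination $\lambda$, together with witnesses $W_n$ or $(\alpha_n,a_n)$ for the failure. We pass to subsequences freely. Every lift of a leaf of $\lambda$ is a limit of lifts of $b_n$, and also of lifts of $b'_n$. The lamination $\lambda$ is not a single closed geodesic, since $b_n$ and $b_n'$ would then eventually both equal it. In particular, both sequences leave every finite set of curves.

Let $\tau_n$ be a test curve of $W_n$ in case (i), and one of $\alpha_n,a_n$ in case (ii). Then $\tau_n$ has a bounded number of self-intersections. Moreover, any domain that $\tau_n$ meets essentially is cut by a curve $c_n$ which is $H$-opposite to $b_n$ and has bounded intersection with $\tau_n$. In case (i), $c_n$ is one of the two curves of $W_n$, because they fill $Y_{W_n}$. In case (ii), $c_n=\tau_n$.

\smallskip
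\textit{Claim.} Let lifts $L_n,L_n'$ of $b_n,b_n'$ converge to the same geodesic $L$, and let lifts $A_n$ of $\tau_n$ converge to a geodesic $A$. Suppose that $A$ and $L$ have a common endpoint $\zeta$. Then $\zeta$ is an endpoint of a lift $\tilde\gamma$ of a closed leaf $\gamma$ of $\lambda$. For large $n$, the endpoints of $L_n$ and $L_n'$ near $\zeta$ lie strictly on one and the same side of $\zeta$. Furthermore, either $A_n=\tilde\gamma$, or $A_n$ crosses $\tilde\gamma$ and its endpoint near $\zeta$ lies on the other side.

\smallskip
The rays of $L$ and $A$ towards $\zeta$ accumulate on a minimal sublamination $\lambda_0\subseteq\lambda$. Suppose that $\lambda_0$ is not closed. Then $\tau_n$ follows $\lambda_0$ closely along longer and longer segments. Choose $c_n$ as above, cutting the supporting domain $Z$ of $\lambda_0$. Each $c_n$ meets $\lambda_0$. A Hausdorff limit of the $c_n$ cannot cross $\lambda_0$ transversely, because $i(c_n,\tau_n)$ is bounded. So it contains $\lambda_0$. By (F4), $\pi_Z(c_n)$ and $\pi_Z(b_n)$ converge to the same boundary point, which is impossible for $H$-opposite curves. Thus $\lambda_0$ is a closed leaf $\gamma$, and $\zeta$ is an endpoint of a lift $\tilde\gamma$.

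Orient $\tilde\gamma$ towards $\zeta$. Define the \textit{slope} of a geodesic crossing $\tilde\gamma$ to be the signed distance along $\tilde\gamma$ from the projection of its right endpoint to the projection of its left endpoint. The lifts of a simple curve have the same slope up to bounded error. Up to scale and bounded error, this slope is the coordinate of the curve on the quasi-line $\C(\gamma)$.

By the collar lemma, lifts of $b_n$ or $b_n'$ which come very close to $\tilde\gamma$ cross it. Also, $\lambda$ contains a leaf spiralling onto $\gamma$. Approximating this leaf, we see that the slopes of $b_n$ and $b_n'$ tend to infinity with the same sign, say positive. Hence the endpoints of $L_n$ and $L'_n$ near $\zeta$ both lie on the left.

Suppose that $A_n\ne\tilde\gamma$. The length of its projection to $\tilde\gamma$ tends to infinity. If $A_n$ did not cross $\tilde\gamma$, it would cross an unbounded number of its own $\gamma$-translates, and $\tau_n$ would have unboundedly many self-intersections. So $A_n$ crosses $\tilde\gamma$, and we may choose $c_n$ crossing $\gamma$. The slopes of $A_n$ and $c_n$ differ by a bounded amount, since otherwise $\tau_n$ and $c_n$ would have unboundedly many intersections in the collar of $\gamma$. If the endpoint of $A_n$ near $\zeta$ were on the left, then the slopes of $c_n$ and $b_n$ would both tend to $+\infty$. This is again impossible for $H$-opposite curves, and the Claim is proved.

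\smallskip
We record a consequence, which holds whether or not $A$ and $L$ share an endpoint.
\begin{itemize}
\item[$(*)$] If $L_n,L_n'\to L$ and $A_n\to A$, then for large $n$ no endpoint of $A_n$ lies in either of the two short closed arcs joining corresponding endpoints of $L_n$ and $L_n'$.
\end{itemize}

Consider case (i). By symmetry we may assume that a lift $L_n$ of $b_n$ passes a test, given by crossing lifts $A_n^1,A_n^2$, which $b_n'$ fails. The three geodesics cross pairwise, so they all meet a ball of universal radius. Simple closed geodesics lie in a fixed compact part of $S$. After applying deck transformations, we may therefore assume that all three sequences converge. Choose lifts $L_n'$ of $b_n'$ with the same limit as $L_n$. By $(*)$, $L_n'$ passes the test, a contradiction.

Consider case (ii). We may assume that the minimum is $r+1$ for $b_n$ and is smaller for $b_n'$, where $0\le r<100\theta$. Then some lift $L_n$ of $b_n$ crosses a lift $B_n$ of $\alpha_n$, as well as $r$ geodesics $A_n^1,\dots,A_n^r$. These are translates, under the stabilizer of $B_n$, of one lift of $a_n$ which crosses $B_n$. Move the point $L_n\cap B_n$ into a fixed compact set, so that $L_n\to L$ and $B_n\to B$, and choose $L_n'\to L$. If all the sequences $A_n^j$ converge to geodesics, then by $(*)$ the lift $L_n'$ crosses $B_n$ and every $A_n^j$. This is a contradiction.

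So some $A_n=A_n^j$ converges to a point $\zeta$ at infinity. It cuts off a shrinking arc $I_n$ containing one endpoint of $L_n$ and one of $B_n$. Hence $\zeta$ is a common endpoint of $L$ and $B$, and the Claim applies with $\tau_n=\alpha_n$.

If $B_n=\tilde\gamma$, then $\alpha_n=\gamma$ and
\[
d_\gamma(a_n,b_n')\ge d_\gamma(\mu,b_n')-H\longrightarrow\infty,
\]
which is a contradiction.

Otherwise $B_n$ crosses $\tilde\gamma$, and the curves $\alpha_n$ leave every finite set. The endpoints of $B_n$ and $L_n$ in $I_n$ lie on opposite sides of $\zeta$, so $\zeta\in I_n$. Thus $A_n$ crosses $\tilde\gamma$. For each fixed $j\ge0$, it also eventually crosses the translate of $B_n$ by $j$ periods of $\gamma$ towards $\zeta$. Hence $d_\gamma(a_n,\alpha_n)\to\infty$, and Behrstock's inequality bounds $d_{\alpha_n}(a_n,\gamma)$ by a uniform constant. By (F3), $d_{\alpha_n}(\gamma,\mu)$ is also at most a uniform constant for large $n$. This contradicts $d_{\alpha_n}(a_n,\mu)\ge\theta$.
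\end{proof}

\begin{proposition}\label{schur}
The functions $\phi_i,\psi_i$ satisfy \textup{(L5)}.
\end{proposition}

\begin{proof}
Let $\sigma=\sigma_K$ be one of these functions. Say that $m\in G$ lies \textit{between} $x$ and $y$ if every $\pi_Z(m)$ is within the constant of (F6) of $[x,y]_Z$. Call two objects \textit{opposite at $m$} if, after translation by $m^{-1}$, each curve of one is $H$-opposite to each curve of the other. By Lemma~\ref{hull} we can fix $H$ with the following property: whenever $m$ lies between $x$ and $y$, each object in $\W_i(x,m)\cup\{x\}$ is opposite at $m$ to each object in $\W_i(y,m)\cup\{y\}$.

Fix $m$. The \textit{state} of an object records whether it is a feature, and lists the classes, in the sense of Lemma~\ref{states}, of the $m^{-1}$-translates of its curves. For a bar, $\alpha$ and $\beta$ are listed first. There are boundedly many states.

Consider a chain $x=V_0,V_1,\dots,V_c,m$ with $c\ge1$, and an object $U$ which is opposite at $m$ to $V_c$ and $V_{c-1}$. By Lemma~\ref{states}, the state of $U$ determines whether $U=V_c$. If $U\ne V_c$, it also determines
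\[
\min\{d_{V_c}(V_{c-1},U),100\theta\}.
\]
When $V_c$ is an annulus, the last hypothesis in part (ii) of that lemma holds because $d_{V_c}(V_{c-1},m)>7\theta$. So the chain defines a partial function from states to a fixed finite set. The \textit{type} of the chain consists of this function and the state of $V_c$. If $c=0$, the type is the state of $x$. There are boundedly many types.

The \textit{table} $\Theta_m(x)$ records which types occur among the chains from $x$ to $m$. For each such type it also records the largest score of a chain of that type, with the last summand omitted. By Lemma~\ref{order}, only $n^{O(1)}$ tables occur for $x$ within distance $O(n)$ of $m$.

Suppose that $m$ lies between $x$ and $y$. Take a chain from $x$ to $m$ and a chain from $y$ to $m$. Remove $m$ from both and join them, reversing the second. Their types determine whether the result is a chain. They also determine the summands of its score at the junction. By Lemma~\ref{cut}(i), an optimal sequence from $x$ to $y$ arises in this way. Therefore
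\begin{equation}\label{tables}
\sigma(x,y)\ \text{ is determined by }\ \Theta_m(x)\ \text{ and }\ \Theta_m(y).
\end{equation}

It remains to choose $m$ by means of kernels of small Schur norm. Let $f,\bar f$ be as in (F6). Let $d$ be the dimension of the cube complex and let $o$ be one of its vertices. For $x\in G$, let $I_x$ be the set of vertices on geodesics from $o$ to $f(x)$. For a vertex $v$, let $E_v(x)$ be the set of initial edges of geodesics from $v$ to $f(x)$. It has at most $d$ elements. The indicator of the condition that $v$ is the median of $o,f(x),f(y)$ equals
\[
1_{I_x}(v)\,1_{I_y}(v)\sum_{F\subseteq E_v(x)\cap E_v(y)}(-1)^{|F|},
\]
so it has Schur norm at most $2^d$. When this condition holds, $m=\bar f(v)$ lies between $x$ and $y$. If moreover $|x^{-1}y|\le n$, then $v$ is within distance $cn$ of both $f(x)$ and $f(y)$, for some constant $c$.

For each $v$, restrict this kernel to the $x$ and $y$ whose images lie within distance $cn$ of $v$. Multiply it by the $\{0,1\}$-valued function of $(\Theta_m(x),\Theta_m(y))$ which, by (\ref{tables}), detects the given level set of $\sigma$. The result has Schur norm $n^{O(1)}$.

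Intervals in the cube complex embed isometrically in $\mathbb Z^d$ \cite{BCGNW}. So each row and each column is non-zero for only $O(n^d)$ vertices $v$. Taking the direct sum of the factorizations, we see that the sum of these kernels over all $v$ has Schur norm $n^{O(1)}$. On $\{|x^{-1}y|\le n\}$ this sum is the indicator of the level set.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a subgroup of the mapping class group of a connected oriented surface of finite type. Then the assembly map
\[
\Ktop(G;D)\longrightarrow K_*(D\rtimes_rG)
\]
is an isomorphism for every separable $G$-$\ca$-algebra $D$.
\end{theorem}

\begin{proof}
The conjecture with coefficients passes to subgroups \cite{CE}, so we may take $G$ to be the whole mapping class group. If the surface has boundary, then capping each boundary component with a twice punctured disc embeds $G$ in the mapping class group of a surface without boundary. If $3g-3+p\le1$, then $G$ is virtually free and \cite{HK} applies.

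In the remaining case, add $200\theta$ to each $\phi_i$ and $\psi_i$. The resulting functions satisfy (L1) and (L2) by Proposition~\ref{fourpoint}, (L3) and (L4) by Lemma~\ref{many}, and (L5) by Proposition~\ref{schur}. Since $G$ is exact \cite{Ha,Ki}, the conclusion follows from Theorem~\ref{abstractBC}.
\end{proof}

\section{More on Cuntz--Pimsner algebras and crossed products}

For these groups we can now identify the $K$-theory of the algebras in the Hao--Ng isomorphism.

\begin{theorem}
Let $G$ be as in Theorem~\ref{main}, acting on a separable non-degenerate $\ca$-correspondence $X$ over a separable $\ca$-algebra. Then
\[
K_*(\O_{X\rtimes_rG})\simeq\Ktop(G;\O_X),
\]
and the canonical surjection $\O_X\rtimes G\to\O_{X\rtimes_rG}$ is surjective on $K$-theory. If $G$ is torsion free and $K_*(\O_X)=0$, then $K_*(\O_{X\rtimes_rG})=0$.
\end{theorem}

\begin{proof}
The isomorphism follows from Theorem~\ref{main} and \cite[Theorem 3.2]{Ka}. Surjectivity holds because the assembly map factors through the full crossed product. Finally, for torsion free $G$, the group $\Ktop(G;D)$ vanishes whenever $K_*(D)$ does \cite{CEO}.
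\end{proof}

No amenability is required of the action. For instance, the same argument shows that $K_*(\O_2\rtimes_rG)=0$ for every action on $\O_2$ of a torsion free subgroup $G$ of a mapping class group. Coefficients with trivial action are also of interest: together with \cite{CEO}, Theorem~\ref{main} shows that the reduced $\ca$-algebra of every subgroup of a mapping class group satisfies the K\"unneth formula for the minimal tensor product.

\end{document}
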